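\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Qs}{{}^{*}\overline{\mathbb{Q}}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{exem}[theo]{Example}
\numberwithin{equation}{section}

\title{Differential Galois groups of equations of bounded height}
\author{Claude}
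\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Galois group of a linear differential system $Y'=AY$ over $\Qb(z)$ is defined by equations whose degree is bounded in terms of the size, the degree and the absolute height of $A$. The bound does not involve the field of definition, and the singularities are arbitrary. In particular, the same three quantities bound the degree of every algebraic solution. We also show that, in any family of systems, the parameters of bounded height at which the Galois group degenerates are not Zariski dense. Finally, we extend the bound to coefficients in the algebraic closure of a finitely generated field, measured by a Moriwaki height.
\end{abstract}

\maketitle

\section*{Introduction}

Differential Galois theory describes the algebraic relations among the solutions of a linear differential equation. Let $k$ be an algebraically closed field of characteristic $0$, and consider a system
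\begin{equation}\label{eq_system}
Y'=AY,\qquad A=P/q,\qquad P\in M_r(k[z]),\quad 0\neq q\in k[z].
\end{equation}
We say that it has \emph{type $(r,d)$} if $q$ and the entries of $P$ have degree at most $d$. Its Galois group $\Gal(A)$ is a closed subgroup of $\GL_r(k)$, well defined up to conjugation. A closed subgroup of $\GL_r(k)$ has \emph{complexity at most $N$} if it is cut out by polynomials of degree at most $N$ in the matrix entries. This condition is invariant under conjugation and under extension of $k$. By B\'ezout's theorem, such a group has at most $N^{r^2}$ connected components. The number of components of $\Gal(A)$ bounds the degree over $k(z)$ of every algebraic solution of \eqref{eq_system}.

The problem of bounding these quantities goes back to the question of Fuchs on equations with algebraic solutions. The type is not enough, as the equation $zy'=y/n$ shows, so the arithmetic of the coefficients must be used. For $k=\Qb$, we define the \emph{height} of \eqref{eq_system} to be the absolute logarithmic Weil height of the tuple of coefficients of $P$ and $q$. The classical methods lead to torsion points and linear relations on Jacobians. The resulting bounds depend on the number field generated by the coefficients. This dependence cannot be removed on the Jacobian, where all torsion points have canonical height zero.

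The problem settled here is whether it can be removed for the differential equation.

\begin{theo}[Corollary \ref{coro_bound}]\label{theo_intro_bound}
For all $r$, $d$ and $H$ there is an integer $N(r,d,H)$ such that the Galois group of every system over $\Qb(z)$ of type $(r,d)$ and height at most $H$ has complexity at most $N(r,d,H)$. In particular, the algebraic solutions of these systems have bounded degree, and the finite groups among their Galois groups have bounded order.
\end{theo}

There are infinitely many such systems, since the degree of the coefficients over $\Q$ is not restricted. Our proof does not give a value for $N(r,d,H)$.

A closely related problem is to describe how the Galois group varies in a family. Let $S\subset\mathbb A^n$ be an irreducible affine variety over $\Qb$. Let $A=P/q$ have coefficients in $\mathcal O(S)$, with $q_s\neq0$ for all $s\in S(\Qb)$. After replacing $S$ by a finite cover of a dense open subset, we may assume that the Galois group of the geometric generic member is the geometric generic fiber of a closed subgroup scheme $\mathcal G\subset\GL_{r,S}$.

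\begin{defi}\label{def_exceptional}
A point $s\in S(\Qb)$ is \emph{exceptional} if $\Gal(A_s)$ is not conjugate to $\mathcal G_s$.
\end{defi}

The exceptional points can be Zariski dense. We show that this requires unbounded height.

\begin{theo}[Corollary \ref{coro_specialization}]\label{theo_intro_spec}
For every $H$, the exceptional points $s\in S(\Qb)$ with $h(s)\leq H$ are not Zariski dense in $S$. In particular, if $S$ is a curve, they are finite in number.
\end{theo}

Thus a system depending on one parameter keeps its generic Galois group at all but finitely many roots of unity. We can also allow transcendental coefficients, using the heights of \cite{Mo}.

\begin{theo}[Theorem \ref{theo_fg}]
Let $K$ be a finitely generated field over $\Q$ with a big and nef polarization. The Galois groups of the systems over $\overline K(z)$ of given type and bounded Moriwaki height have bounded complexity.
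\end{theo}

The proofs take place in the field of sequences of algebraic numbers of bounded height, modulo an ultrafilter. The main case is that of rank one connections on a curve, which are parametrized by the universal vector extension of the Jacobian. A long relation among such connections produces a point with very many multiples of bounded height. We choose a multiple which is divisible by all small primes and whose coordinate in one vector direction is transcendental over the remaining data. Its $p$-curvatures vanish, so this coordinate satisfies a congruence of degree $O(p)$ modulo each prime $p$. Since $\sum_p(\log p)/p$ diverges, these congruences contradict the bound on the height.

\subsection*{Comparison with previous works}
Risch \cite{Ri} and Baldassarri--Dwork \cite{BD} bound the relevant torsion orders by reduction modulo primes of a field of definition. Compoint--Singer \cite{CS} compute reductive Galois groups, and Hrushovski \cite{Hr} computes arbitrary ones. The estimates of Masser \cite{Ma} and Bertrand \cite{Be} for linear relations on algebraic groups, which apply to these computations, also depend on the field. The part of the problem that is uniform for purely group-theoretic reasons was isolated in \cite{Hr} and made explicit in \cite{Fe,AMP}. We use it as Lemma \ref{lemm_envelope}, and our reduction to characters of the identity component follows \cite{CS,Hr}.

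Singer \cite{Si} showed that the locus with a given Galois group need not be constructible. Hrushovski \cite{Hr} and Feng--Wibmer \cite{FW} proved that the non-exceptional points are Zariski dense. Their arguments ask that a finitely generated group of sections of a Jacobian specialize injectively. This can fail on a dense set of bounded height, so it does not give Theorem \ref{theo_intro_spec}; see Example \ref{exem_limits}.

Cohen \cite{Co} and Chambert-Loir \cite{CL} studied the unbounded growth of the height of torsion points on vector extensions. Schmidt \cite{Sc} and Masser--Zannier \cite{MZ} proved finiteness theorems for torsion in one-parameter families of such extensions, by point counting. The rank one step of our proof concerns arbitrary relations and any number of parameters. Its final step adapts the idea of Bombieri--Zannier \cite{BZ} that splitting conditions at many primes force large height. The use of $p$-curvature for rank one equations is classical; see \cite{CC}. Heights in nonstandard number fields go back at least to Robinson--Roquette \cite{RR}.

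\subsection*{Organization of the paper}
Section \ref{sec_field} introduces the field of sequences of bounded height and proves an algebraicity criterion for its elements.

Section \ref{sec_curves} shows that differentials over this field which are independent modulo logarithmic differentials remain so after specialization.

Section \ref{sec_galois} proves the corresponding statement for Galois groups and deduces the three theorems above.

\section{Sequences of bounded height}\label{sec_field}

\subsection{The field of bounded sequences}\label{subsec_field}
For a place $v$ of a number field $L$, let $|\cdot|_v$ extend the usual or the $p$-adic absolute value of $\Q$, and put $n_v=[L_v:\Q_v]/[L:\Q]$. For a tuple $x$ in $L$, let $\|x\|_v$ be the maximum of the absolute values of its entries, and put
\[
h(x)=\sum_v n_v\log\max\{1,\|x\|_v\}.
\]

Fix a nonprincipal ultrafilter on $\mathbb N$. The expressions ``for almost all $i$'', ``bounded'' and ``tends to infinity'', applied to sequences indexed by $i$, refer to this ultrafilter. Let $\Qs$ be the corresponding ultrapower of $\Qb$. It is an algebraically closed field. We write $(x_i)$ for a sequence representing $x\in\Qs$, and call $x$ its \emph{limit}.

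\begin{defi}
We denote by $\bk$ the set of $x\in\Qs$ such that $h(x_i)$ is bounded.
\end{defi}

\begin{lemm}\label{lemm_field}
\begin{enumerate}
\item $\bk$ is an algebraically closed subfield of $\Qs$ containing $\Qb$.
\item A sequence of rational numbers whose limit lies in $\bk$ is constant for almost all $i$.
\item Let $\alpha_1,\dots,\alpha_n\in\bk$. For almost all $i$, the $\Q$-linear relations among $\alpha_{1,i},\dots,\alpha_{n,i}$ are exactly those among $\alpha_1,\dots,\alpha_n$.
\end{enumerate}
\end{lemm}

\begin{proof}
Part (1) follows from the usual bounds for the height of a sum, a product, an inverse and a root of a monic polynomial. Part (2) is the Northcott property of $\Q$.

For (3), it suffices to show that linear independence is preserved. We use induction on $n$, the case $n=1$ being clear. Suppose that, for almost all $i$, the numbers $\alpha_{1,i},\dots,\alpha_{n-1,i}$ are independent and $\alpha_{n,i}=\sum_{j<n}c_{j,i}\alpha_{j,i}$ with $c_{j,i}\in\Q$. There are $\sigma_1,\dots,\sigma_{n-1}\in\Gal(\Qb/\Q)$, depending on $i$, such that the matrix $(\sigma_l\alpha_{j,i})_{l,j<n}$ is invertible. The height is Galois invariant, so Cramer's rule shows that the $c_{j,i}$ have bounded height. By (2) they are constant for almost all $i$. Hence $\alpha_1,\dots,\alpha_n$ are dependent.
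\end{proof}

We will specialize geometric objects as follows. A finite collection of varieties, morphisms and differentials over $\Qs$ spreads out over a finitely generated $\Qb$-subalgebra $B\subset\Qs$. Since $B$ is finitely presented, representatives of its generators define points $t_i\in(\Spec B)(\Qb)$ for almost all $i$. Any given proper closed subset of $\Spec B$ is avoided by almost all $t_i$. For an object $X$, we write $X_i$ for its fiber at $t_i$. Every constructible property of $X$ then holds for almost all $X_i$, and for a variety $X$ the set $X(\Qs)$ is the ultraproduct of the sets $X_i(\Qb)$.

If the objects are defined over $\bk$, we take $B\subset\bk$, so that the $t_i$ have bounded height. Objects of finite type over $\Qs(z)$ are specialized to $\Qb(z)$ in the same way, by spreading out over a ring $B[z,1/q]$.

\subsection{An algebraicity criterion}

\begin{prop}\label{prop_criterion}
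Let $x\in\bk^n$ and $\zeta\in\bk$. For a place $v$ of $\Q(x_i,\zeta_i)$, put $T_v=\max\{1,\|x_i\|_v,|\zeta_i|_v\}$. Suppose that for every prime $p$ there is a polynomial $\Psi_p\in\Z[X_1,\dots,X_n,Z]$, monic in $Z$ and of total degree at most $2p$, such that for almost all $i$
\begin{equation}\label{eq_congruence}
|\Psi_p(x_i,\zeta_i)|_v\leq|p|_v\,T_v^{2p}\qquad\text{for all }v\mid p.
\end{equation}
Then $\zeta$ is algebraic over $\Q(x)$.
\end{prop}

\begin{proof}
Suppose not. Then $B=\Z[x,\zeta]\subset\bk$ is a polynomial ring in $\zeta$ over $\Z[x]$. Let $B_D$ be the subgroup generated by the monomials in $x,\zeta$ of degree at most $D$, and let $N_D$ be its rank. For large $D$, the rank $N_D$ is a polynomial in $D$. Fix $\varepsilon\in(0,1)$ such that, with $D'=\lfloor(1-\varepsilon)D\rfloor$, we have $N_{D'}\geq N_D/2$ for large $D$. Fix also $H$ with $h(x_i,\zeta_i)\leq H$ for almost all $i$.

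The graded ring $\bigoplus_D B_D/B_{D-1}$ is Noetherian, so its $\Z$-torsion ideal is killed by a nonzero integer. Thus there is $p_0$ such that it has no $p$-torsion for $p\geq p_0$. For these primes, all the maps $B_D/pB_D\to B/pB$ are injective.

Let $\mathcal P$ be a finite set of primes $p\geq p_0$, and let $D$ be large. For $p\in\mathcal P$, put
\[
\psi_p=\Psi_p(x,\zeta),\qquad j_p=\Big\lfloor\frac{\varepsilon D}{2p}\Big\rfloor,\qquad I_p=p^{j_p}B_D+\psi_p^{j_p}B_{D'}\subset B_D.
\]
Being monic in $\zeta$, the element $\psi_p$ is not a zero divisor in $B/pB$. Therefore multiplication by $\psi_p^{j_p}$ induces an injection $B_{D'}/pB_{D'}\to B_D/pB_D$, and
\[
[B_D:I_p]=p^{j_p(N_D-N_{D'})}\leq p^{j_pN_D/2}.
\]
Set $M=\prod_{p\in\mathcal P}p^{j_p/2}$. The intersection of the $I_p$ has index at most $M^{N_D}$. Choose $N_D$ linearly independent monomials in $B_D$. By the pigeonhole principle, some nonzero $F\in\bigcap_pI_p$ is a combination of them with integer coefficients of absolute value at most $M$.

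For almost all $i$, we have $F_i\neq0$, the identities expressing $F\in I_p$ hold at $(x_i,\zeta_i)$, and \eqref{eq_congruence} holds for all $p\in\mathcal P$. Since $2pj_p+D'\leq D$, we obtain
\[
|F_i|_v\leq
\begin{cases}
N_DM\,T_v^D&\text{if }v\mid\infty,\\
|p|_v^{j_p}\,T_v^D&\text{if }v\mid p\text{ and }p\in\mathcal P,\\
T_v^D&\text{otherwise.}
\end{cases}
\]
The product formula gives $0\leq\log N_D-\log M+DH$. Dividing by $D$ and letting $D\to\infty$, we find
\[
\frac{\varepsilon}{4}\sum_{p\in\mathcal P}\frac{\log p}{p}\leq H.
\]
Neither $\varepsilon$ nor $H$ depends on $\mathcal P$, so this is false for large $\mathcal P$.
\end{proof}

\section{Logarithmic differentials on curves}\label{sec_curves}

In this section, $C$ is a smooth connected projective curve of genus $g$ over $\bk$. A rational differential is \emph{logarithmic} if it equals $d\varphi/\varphi$ for a nonzero rational function $\varphi$. We say that it is \emph{of the third kind} if its poles are simple and its residues are integers. Differentials $u_1,\dots,u_m$ are \emph{logarithmically independent} if $\sum c_ju_j$ is not logarithmic for any nonzero $c\in\Z^m$.

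\begin{theo}\label{theo_rank_one}
If rational differentials $u_1,\dots,u_m$ on $C$ are logarithmically independent, then so are $u_{1,i},\dots,u_{m,i}$ on $C_i$, for almost all $i$.
\end{theo}

The difficulty is that a relation on $C_i$ may depend on $i$. The proof is given in \S\ref{subsec_proof}, after three lemmas.

\subsection{Heights on the universal vector extension}
The differentials of the third kind, modulo the logarithmic ones, form the group of isomorphism classes of line bundles with connection on $C$. This is the group of points of the universal vector extension
\[
0\longrightarrow V\longrightarrow E\stackrel{\pi}{\longrightarrow}J\longrightarrow0
\]
of the Jacobian $J$, where $V=H^0(C,\Omega^1_C)$. The construction works in families and commutes with base change \cite[Chapter I]{MM}. In particular, taking the class $[\eta]\in E$ of a differential commutes with specialization. Over $\CC$, monodromy identifies $E$ analytically with $(\CC^\times)^{2g}$. Hence $E$ contains no abelian variety of positive dimension.

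Let $a_1,\dots,a_m\in E(\bk)$. For $c\in\Z^m$, write $a(c)_i=\sum_jc_ja_{j,i}\in E_i(\Qb)$, and let
\[
\Lambda_i=\{c\in\Z^m\mid a(c)_i=0\}.
\]
We use the maximum norm on $\R^m$.

\begin{lemm}\label{lemm_height}
Let $c_i\in\Z^m$ be at distance at most $1$ from $\Lambda_i\otimes\R$. Then the limit of the points $a(c_i)_i$ belongs to $E(\bk)$.
\end{lemm}

\begin{proof}
Let $b\in E(\Qs)$ be this limit. Embed $J$ in a projective space by a symmetric very ample line bundle. The $J_i$ are fibers of an abelian scheme at points of bounded height. By the Silverman--Tate estimate \cite{Sil}, \cite[Theorem A.1]{DGH}, the Weil height and the N\'eron--Tate height $\widehat h$ on $J_i(\Qb)$ differ by a bound independent of $i$. The function $c\mapsto\widehat h(\pi a(c)_i)$ extends to a positive semidefinite quadratic form on $\R^m$. It has bounded coefficients and vanishes on $\Lambda_i\otimes\R$. Its value at $c_i$ is therefore bounded, and $\pi b\in J(\bk)$.

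We turn to the vector part. Fix a basis of $V$. Let $X_\alpha$ be the projective coordinates and let $J_\alpha=\{X_\alpha\neq0\}\subset J$. Since $J_\alpha$ is affine, $\pi$ has a section $s_\alpha$ over it, defined over $\bk$. Let $L_i$ be a number field over which the $a_{j,i}$ and all the specialized data are defined. For a place $v$ of $L_i$ and $y\in E_i(L_i)$, put
\[
\theta_v(y)=y-s_{\alpha,i}(\pi y)\in L_i^g,
\]
where $\alpha$ is the first index at which $|X_\alpha(\pi y)|_v$ is maximal. Set
\[
\ell(y)=\sum_vn_v\log\max\{1,\|\theta_v(y)\|_v\}.
\]

Suppose that $y$ is the limit of points $y_i\in E_i(L_i)$ and that $\pi y\in J(\bk)$. The vectors $y-s_\alpha(\pi y)$, for those $\alpha$ with $\pi y\in J_\alpha$, differ from one another by elements of $\bk^g$. For almost all $i$, every $\theta_v(y_i)$ is the specialization of one of them. Thus $\ell(y_i)$ differs by a bounded amount from the height of any one of these specializations. Consequently
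\begin{equation}\label{eq_ell}
y\in E(\bk)\quad\Longleftrightarrow\quad\ell(y_i)\text{ is bounded}.
\end{equation}
In particular, the $\ell(a_{j,i})$ are bounded.

The function $s_\alpha(P)+s_\beta(Q)-s_\gamma(R)$ is regular on the closed subvariety $P+Q=R$ of $J_\alpha\times J_\beta\times J_\gamma$. It is given by polynomials over $\bk$ in the affine coordinates of $P$, $Q$ and $R$. In the charts used to define $\theta_v$, these coordinates have absolute value at most $1$. Hence, for all $y,y'\in E_i(L_i)$,
\begin{equation}\label{eq_defect}
\|\theta_v(y+y')-\theta_v(y)-\theta_v(y')\|_v\leq\Delta_v,
\end{equation}
where $\Delta_v\geq1$ and $\sum_vn_v\log\Delta_v$ is bounded independently of $i$.

Put $M_v=\max\{\Delta_v,\max_j\|\theta_v(a_{j,i})\|_v\}$. If $v$ is finite, \eqref{eq_defect} shows that the points $y$ with $\|\theta_v(y)\|_v\leq M_v$ form a subgroup. So $\|\theta_v(b_i)\|_v\leq M_v$.

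If $v$ is infinite, \eqref{eq_defect} shows that $\widehat\theta_v(y)=\lim_n2^{-n}\theta_v(2^ny)$ exists in $\CC^g$, is additive, and is within $\Delta_v$ of $\theta_v(y)$. The map $c\mapsto\widehat\theta_v(a(c)_i)$ extends to an $\R$-linear map vanishing on $\Lambda_i\otimes\R$. It follows that $\|\theta_v(b_i)\|_v\leq(2m+1)M_v$.

Summing over $v$, we see that $\ell(b_i)$ is bounded. We conclude by \eqref{eq_ell}.
\end{proof}

\subsection{Congruences for Taylor coefficients}
We need the following form of Eisenstein's theorem.

\begin{lemm}\label{lemm_eisenstein}
Let $k_1\subset\bk$ be an algebraically closed field of definition of $C$. Let $t\in k_1(C)$ be a uniformizer at $P\in C(k_1)$, and let $f\in k_1(C)$ be regular at $P$. There are a finite tuple $x$ in $k_1$ and integer polynomials $F_n$ of degree at most $n+1$ such that, for almost all $i$, the expansion of $f_i$ at $P_i$ is $\sum_{n\geq0}F_n(x_i)t^n$.
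\end{lemm}

\begin{proof}
Let $M(t,X)$ be an irreducible polynomial with $M(t,f)=0$, and let $\mu$ be the order of $\partial_XM(t,f)$ at $P$. Write $f=f^\flat+t^{\mu+1}\phi$, where $f^\flat\in k_1[t]$ has degree at most $\mu+1$ and $\phi(P)=0$. Expand $M(t,f^\flat+t^{\mu+1}\phi)=0$ in powers of $\phi$ and divide by $t^{2\mu+1}$. This gives an equation $\phi=t\,\Phi(t,\phi)$ with $\Phi\in k_1[t,X]$. The equation and the condition $\phi(P)=0$ specialize for almost all $i$. By induction on $n$, they express the $n$-th coefficient of $\phi$ as a universal integer polynomial of degree at most $n$ in the coefficients of $\Phi$. Take for $x$ the coefficients of $\Phi$ and $f^\flat$.
\end{proof}

The next lemma is the vanishing of the $p$-curvature of a $p$-th tensor power. It makes no assumption on the zeros and poles of $\varphi$.

\begin{lemm}\label{lemm_curvature}
Let $O$ be the ring of integers of a finite extension of $\Q_p$. Suppose that $f=pf_1+\varphi'/\varphi$, with $f,f_1\in O[[t]]$ and $0\neq\varphi\in\Frac O[[t]]$. Then $f(0)^p+f^{(p-1)}(0)\in pO$.
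\end{lemm}

\begin{proof}
Let $\varpi$ be a uniformizer of $O$, and let $\mathcal O$ be the localization of $O[[t]]$ at the prime ideal $(\varpi)$. It is stable under $d/dt$. The map $\psi(u)=u^p+u^{(p-1)}$ induces an additive map from $\mathcal O/p\mathcal O$ to itself.

Let $\gamma\in O[[t]]$ be not divisible by $\varpi$, and put $u=\gamma'/\gamma\in\mathcal O$. By Fa\`a di Bruno's formula,
\[
\frac{\gamma^{(p)}}{\gamma}=\sum_{m_1+2m_2+\dots+pm_p=p}\frac{p!}{\prod_lm_l!\,(l!)^{m_l}}\prod_l\big(u^{(l-1)}\big)^{m_l}\equiv\psi(u)\pmod{p\mathcal O}.
\]
Since $\gamma^{(p)}\in p!\,O[[t]]$, we get $\psi(u)\in p\mathcal O$. Now $\varphi$ is a constant times a quotient of two such series $\gamma$. Hence $\psi(f)\in p\mathcal O\cap O[[t]]=pO[[t]]$, and we evaluate at $t=0$.
\end{proof}

\subsection{Specialization of independent differentials}\label{subsec_proof}

\begin{proof}[Proof of Theorem \ref{theo_rank_one}]
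Suppose that the $u_{j,i}$ are logarithmically dependent for almost all $i$.

\textbf{Step 1:} We reduce to differentials of the third kind. Let $\Lambda$ be the group of $c\in\Z^m$ such that $\sum c_ju_j$ is of the third kind. Choose a uniformizer at each pole of the $u_j$. Apply Lemma \ref{lemm_field}(3) to the number $1$ and all the coefficients of the polar parts of the $u_j$. For almost all $i$, it shows that $c\in\Lambda$ whenever $\sum c_ju_{j,i}$ is of the third kind. In particular, all the relations on $C_i$ lie in $\Lambda$, and $\Lambda\neq0$. Replacing the $u_j$ by the combinations given by a basis of $\Lambda$, we may assume that they are of the third kind.

Put $a_j=[u_j]\in E(\bk)$. These points are linearly independent over $\Z$, while $\Lambda_i\neq0$ for almost all $i$.

\textbf{Step 2:} We construct a point with many multiples of bounded height. Let $e_i$ be a shortest nonzero vector of $\Lambda_i$. Its norm tends to infinity, for otherwise a fixed relation would hold among the $a_j$. Choose integers $Q_i\geq2$ tending to infinity with $Q_i^m<\|e_i\|$. Dirichlet's approximation theorem, applied to $e_i/\|e_i\|$, gives $c_i\in\Z^m$ with
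\[
0<\|c_i\|\leq Q_i^{m-1},\qquad\operatorname{dist}(c_i,\R e_i)\leq1/Q_i.
\]
For every integer $n$ with $0<|n|\leq Q_i$, we then have
\begin{equation}\label{eq_multiples}
nc_i\notin\Lambda_i,\qquad\operatorname{dist}(nc_i,\Lambda_i\otimes\R)\leq1.
\end{equation}
Choose factorials $M_i$ tending to infinity such that $Q_i/M_i$ tends to infinity. Let $b$ be the limit of $b_i=a(M_ic_i)_i$. By \eqref{eq_multiples} and Lemma \ref{lemm_height}, $b$ is a point of infinite order in $E(\bk)$.

\textbf{Step 3:} We pass to a generic multiple. Let $k_0\subset\bk$ be a countable algebraically closed field over which $C$, the $u_j$ and $b$ are defined. Let $G$ be the identity component of the Zariski closure of $\Z b$ in $E$. It is defined over $k_0$ and has positive dimension. List its proper closed $k_0$-subvarieties as $W_1,W_2,\dots$, and choose nonzero integers $\nu_l$ with
\[
\nu_lb\in G\setminus(W_1\cup\dots\cup W_l).
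\]
Let $I_l$ be the set of $i\geq l$ for which the specialization of this condition holds and $|\nu_l|M_i\leq Q_i$. It belongs to the ultrafilter. For $i\in I_1$, let $l(i)$ be the largest $l$ with $i\in I_l$. The limit $b^*$ of the points $\nu_{l(i)}b_i$ lies in $G$ and in no $W_l$. So it is a generic point of $G$ over $k_0$. By \eqref{eq_multiples} and Lemma \ref{lemm_height}, $b^*\in E(\bk)$.

Since $G$ is not an abelian variety, the vector space $G\cap V$ contains a nonzero differential $\omega$, which we take over $k_0$. Let $k_1\subset\bk$ be the algebraic closure of the field generated over $k_0$ by the image of $b^*$ in $G/\mathbb G_{\mathrm a}\omega$. The transcendence degree of $k_1/k_0$ is $\dim G-1$, so $b^*\notin E(k_1)$. Lift that image to a point of $G(k_1)$, and represent the lift by a differential $\eta$ of the third kind over $k_1$. Then
\[
b^*=[\eta+\zeta\omega]\qquad\text{with }\zeta\in\bk\setminus k_1.
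\]
For almost all $i$, there are therefore integers $n_{j,i}$ and a function $\varphi_i\in\Qb(C_i)^\times$ such that
\begin{equation}\label{eq_divisible}
\eta_i+\zeta_i\omega_i=M_i\sum_jn_{j,i}u_{j,i}+\frac{d\varphi_i}{\varphi_i}.
\end{equation}

\textbf{Step 4:} We show that $\zeta\in k_1$, which is a contradiction. Choose $P\in C(k_1)$ which is neither a zero of $\omega$ nor a pole of $\eta$ or of any $u_j$. Choose a uniformizer $t\in k_1(C)$ at $P$ with $(\omega/dt)(P)=1$, and a function $w$ regular at $P$ with $k_1(C)=k_1(t,w)$. Let $x$ be a tuple in $k_1$ that serves in Lemma \ref{lemm_eisenstein} for all of $\eta/dt$, $\omega/dt$, $u_j/dt$ and $w$. For almost all $i$, we have an expansion
\[
f_i:=\frac{\eta_i+\zeta_i\omega_i}{dt}=\sum_{n\geq0}\big(F_n(x_i)+\zeta_i\widetilde F_n(x_i)\big)t^n,
\]
where $F_n$ and $\widetilde F_n$ are integer polynomials of degree at most $n+1$, and we may take $\widetilde F_0=1$. For a prime $p$, set
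\[
\Psi_p=(F_0+Z)^p+(p-1)!\,\big(F_{p-1}+Z\widetilde F_{p-1}\big).
\]
This polynomial is monic in $Z$ and has degree at most $2p$. Moreover,
\[
\Psi_p(x_i,\zeta_i)=f_i(0)^p+f_i^{(p-1)}(0).
\]

For almost all $i$ we have $p\mid M_i$. Fix such an $i$ and a place $v\mid p$ of $\Q(x_i,\zeta_i)$, and define $T_v$ as in Proposition \ref{prop_criterion}. Write $\varphi_i$ as a quotient of polynomials in $t$ and $w_i$. Let $O$ be the ring of integers of a finite extension of the completion at $v$ containing their coefficients. Choose $\tau\in O$ with $|\tau|_v=T_v^{-2}$. The degree bounds show that the series
\[
\tau f_i(\tau t),\qquad\tau\,(u_{j,i}/dt)(\tau t),\qquad\tau\,w_i(\tau t)
\]
lie in $O[[t]]$. In particular $\varphi_i(\tau t)\in\Frac O[[t]]$. We may thus apply Lemma \ref{lemm_curvature} to the pullback of \eqref{eq_divisible} under $t\mapsto\tau t$. It gives $\tau^p\Psi_p(x_i,\zeta_i)\in pO$, which is \eqref{eq_congruence}. By Proposition \ref{prop_criterion}, $\zeta$ is algebraic over $\Q(x)\subset k_1$.
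\end{proof}

\section{Galois groups over fields of characteristic zero}\label{sec_galois}

We use Picard--Vessiot theory as in \cite[Chapter 1]{PS}. For $A\in M_r(k(z))$, let $X$ be a matrix of indeterminates, and give $k(z)[X,1/\det X]$ the derivation $X'=AX$. A Picard--Vessiot ring $R$ is a quotient of this ring by a maximal differential ideal. The Galois group $G$ is the stabilizer of that ideal under right multiplication of $X$ by $\GL_r(k)$, and $\Spec R$ is a $G$-torsor over $k(z)$. If $k'\supset k$ is algebraically closed, then $R\otimes_{k(z)}k'(z)$ is a Picard--Vessiot ring with group $G_{k'}$; see \cite[\S1.3]{Ka}.

\subsection{Specialization of Galois groups}

\begin{theo}\label{theo_main}
Let $A\in M_r(\bk(z))$ have Galois group $G\subset\GL_r(\bk)$. Then $\Gal(A_i)$ is conjugate to $G_i$ for almost all $i$.
\end{theo}

We need two more lemmas. The first is due to Hrushovski \cite[\S3]{Hr}; see also \cite[Appendix B]{Fe} and \cite{AMP}. It is usually stated in the equivalent form that $\Gamma$ contains the common kernel of the characters of $\widetilde\Gamma^\circ$.

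\begin{lemm}\label{lemm_envelope}
For every $r$ there is an integer $N_0$ with the following property. Every closed subgroup $\Gamma\subset\GL_r(\Qb)$ is contained in a closed subgroup $\widetilde\Gamma$ of complexity at most $N_0$, all of whose unipotent elements belong to $\Gamma$.
\end{lemm}

The second is a version of the Fuchs relation.

\begin{lemm}\label{lemm_fuchs}
Let $B\in M_n(\bk(z))$. Suppose that $f_i\in\Qb[z]^n$ has coprime entries and satisfies $f_i'-B_if_i=u_if_i$ for some $u_i\in\Qb(z)$. Then $\deg f_i$ is bounded.
\end{lemm}

\begin{proof}
Choose $0\neq q\in\bk[z]$ such that $qB$ is a polynomial matrix. Since the entries of $f_i$ are coprime, $q_iu_i$ is a polynomial. Its degree is at most $\max\{\deg q,\deg qB\}$. So the $u_i$ have a limit $u\in\Qs(z)$, whose finite poles are zeros of $q$ and hence lie in $\bk$.

Let $P\in\mathbb P^1(\bk)$, and let $t=z-P$, or $t=1/z$ if $P=\infty$. Consider the forms $\eta\in\Qs((t))\,dt$ for which
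\begin{equation}\label{eq_formal}
df-Bf\,dz=\eta f
\end{equation}
has a nonzero solution $f\in\Qs((t))^n$. We claim that their residues lie in $\bk$. Such an $f$ spans a rank one submodule of a fixed differential module of rank $n$. The isomorphism class of this submodule determines the residue of $\eta$ modulo $\Z$. By the Jordan--H\"older theorem, the residues form at most $n$ classes modulo $\Z$. On the other hand, the set of residues is stable under $\operatorname{Aut}(\Qs/\bk)$, acting on coefficients. The orbit of an element $\rho\notin\bk$ contains $\rho+\bk$, since $\rho$ is transcendental over $\bk$. This proves the claim.

At a finite point $P$, the coefficientwise limit of the expansions of the $f_i$ at $P_i$ solves \eqref{eq_formal} with $\eta=u\,dz$. It is nonzero because $f_i(P_i)\neq0$. At infinity, let $\delta\in\Qs$ be the limit of $\delta_i=\deg f_i$. The coefficientwise limit of $t^{\delta_i}f_i(1/t)$ is nonzero and solves \eqref{eq_formal} with $\eta=u\,dz+\delta\,dt/t$. The residues of $u\,dz$ sum to zero, so the claim gives $\delta\in\bk$. Now apply Lemma \ref{lemm_field}(2).
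\end{proof}

\begin{proof}[Proof of Theorem \ref{theo_main}]
Let $R$ be a Picard--Vessiot ring of $A$ with group $G$. For almost all $i$, its specialization $R_i$ is a differential quotient of $\Qb(z)[X,1/\det X]$ with $X'=A_iX$, and $\Spec R_i$ is a $G_i$-torsor over $\Qb(z)$. Let $\overline R_i$ be a quotient of $R_i$ by a maximal differential ideal. It is a Picard--Vessiot ring of $A_i$. Its group $\Gamma_i$ stabilizes a nonempty subscheme of a $G_i$-torsor in $\GL_r$, so $\Gamma_i\subset G_i$. We will show that equality holds for almost all $i$.

\textbf{Step 1:} Let $\Sigma_i\supset\Gamma_i$ be closed subgroups of $\GL_r(\Qb)$ of complexity at most a fixed $N$. We claim that $\Sigma_i\supset G_i$ for almost all $i$.

The group $\GL_r$ acts by right translation on the space of polynomials of degree at most $N$ on $M_r$. Let $\rho$ be the resulting representation on the exterior algebra $W$ of this space. As in Chevalley's theorem, $\Sigma_i$ is the stabilizer of a line $\Qb w_i\subset W$, namely the top exterior power of the subspace of polynomials vanishing on $\Sigma_i$.

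Put $B=d\rho(A)$. The vector $\rho(X)w_i$, with entries in $\overline R_i$, solves the system with matrix $B_i$. The ratios of its entries are fixed by $\Gamma_i$. Hence it is proportional to a vector $f_i$ with coprime entries in $\Qb[z]$, and $f_i'-B_if_i$ is a rational multiple of $f_i$. By Lemma \ref{lemm_fuchs}, the $f_i$ have bounded degree. Their limit is a nonzero vector $f$ over $\Qs[z]$ such that $f'-Bf$ is a rational multiple of $f$.

Work now in the Picard--Vessiot ring $R\otimes_{\bk(z)}\Qs(z)$. The derivative of $\rho(X)^{-1}f$ is a multiple of this vector, so the ratios of its entries are constants. Thus
\[
\rho(X)\widetilde w\wedge f=0
\]
for some nonzero vector $\widetilde w\in W(\Qs)$, where the wedge is taken in $\bigwedge^2W$. Since $f$ is fixed by the Galois group, $G$ stabilizes the line spanned by $\widetilde w$. These facts specialize. So, for almost all $i$, the group $G_i$ stabilizes $\Qb\widetilde w_i$, and $\rho(X)\widetilde w_i\wedge f_i=0$ holds in $R_i$, hence in $\overline R_i$. It follows that $\Qb\widetilde w_i=\Qb w_i$, which proves the claim.

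\textbf{Step 2:} Suppose that $\Gamma_i\neq G_i$ for almost all $i$. We find a character detecting this. Let $\chi_1,\dots,\chi_m$ be a basis of the character group of $G^\circ$. The map $\chi=(\chi_1,\dots,\chi_m):G^\circ\to\Gm^m$ is surjective. Its kernel $U$ is the product of the unipotent radical and the derived group of $G^\circ$. Hence $U$ is a product of finitely many unipotent one-parameter subgroups. The same statements hold for almost all specializations.

Apply Step 1 to the groups $\widetilde\Gamma_i$ of Lemma \ref{lemm_envelope}. We get $G_i\subset\widetilde\Gamma_i$, and therefore $U_i\subset\Gamma_i$. The groups $\Gamma_iG_i^\circ$ are specializations of finitely many unions of components of $G$, so they also have bounded complexity. Step 1 gives $\Gamma_iG_i^\circ=G_i$. Thus $\Gamma_i\cap G_i^\circ$ is a proper closed subgroup of $G_i^\circ$ containing $U_i$. Its image in $\Gm^m$ is a proper closed subgroup. So there is a nonzero $c_i\in\Z^m$ such that
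\begin{equation}\label{eq_character}
\prod_j\chi_{j,i}^{c_{j,i}}=1\quad\text{on }\Gamma_i\cap G_i^\circ.
\end{equation}

\textbf{Step 3:} We convert \eqref{eq_character} into a relation among differentials. The ring $R^{G^\circ}$ is a field of degree $[G:G^\circ]$ over $\bk(z)$. Let $C$ be the smooth projective curve with this function field. Then $\Spec R$ is a $G^\circ$-torsor over $\bk(C)$. By Hilbert's Theorem 90, there are units $y_j\in R^\times$ on which $G^\circ$ acts through $\chi_j$. Put $u_j=(y_j'/y_j)\,dz$, a rational differential on $C$. If $\sum c_ju_j=d\varphi/\varphi$, then $\varphi^{-1}\prod y_j^{c_j}$ is a constant, so $\prod\chi_j^{c_j}=1$ and $c=0$. Hence the $u_j$ are logarithmically independent.

For almost all $i$, specialization gives an embedding $\Qb(C_i)\to R_i$ whose image is fixed by $G_i^\circ$. As $\Qb(C_i)$ is a field, it also embeds in $\overline R_i$. The fixed field of $\Gamma_i\cap G_i^\circ$ in $\Frac\overline R_i$ contains $\Qb(C_i)$, and its degree over $\Qb(z)$ is
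\[
[\Gamma_i:\Gamma_i\cap G_i^\circ]=[G_i:G_i^\circ]=[\Qb(C_i):\Qb(z)].
\]
So the two fields coincide. By \eqref{eq_character}, the image $\varphi_i$ of the unit $\prod_jy_{j,i}^{c_{j,i}}$ in $\overline R_i$ lies in $\Qb(C_i)^\times$. Then $\sum_jc_{j,i}u_{j,i}=d\varphi_i/\varphi_i$ for almost all $i$, contradicting Theorem \ref{theo_rank_one}.
\end{proof}

\begin{coro}\label{coro_bound}
The Galois groups of the systems over $\Qb(z)$ of type $(r,d)$ and height at most $H$ have complexity at most a constant $N(r,d,H)$.
\end{coro}

\begin{proof}
Otherwise there are such systems $A_i=P_i/q_i$ for which $\Gal(A_i)$ does not have complexity at most $i$. The coefficientwise limits of $P_i$ and $q_i$ define $A\in M_r(\bk(z))$. Its Galois group $G$ has complexity at most $N$ for some $N$, and so do almost all $G_i$. This contradicts Theorem \ref{theo_main}.
\end{proof}

\begin{coro}\label{coro_specialization}
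In the setting of Definition \ref{def_exceptional}, the exceptional points of height at most $H$ are not Zariski dense in $S$.
\end{coro}

\begin{proof}
Suppose that they are dense. Since $S$ has countably many closed subsets over $\Qb$, we can choose among them a sequence $(s_i)$ having only finitely many terms in each proper closed subset. Its limit $s\in S(\bk)$ is a generic point of $S$. So $\mathcal G_s$ is the Galois group of $A_s\in M_r(\bk(z))$ in a suitable basis. By Theorem \ref{theo_main}, almost all $s_i$ are non-exceptional, a contradiction.
\end{proof}

\begin{coro}
Let $A\in M_r(\Qb(s_1,\dots,s_n,z))$. There is a finite union of proper algebraic subgroups of $\Gm^n$ such that, for every torsion point $s$ outside it, $A_s$ is defined and $\Gal(A_s)$ has the same dimension and the same number of components as the generic Galois group.
\end{coro}

\begin{proof}
Choose a finite cover $S$ of a dense affine open subset of $\Gm^n$ on which $A$ and $\mathcal G$ are defined, and such that the fibers of $\mathcal G$ have constant dimension and number of components. The points of $S$ above torsion points have bounded height. By Corollary \ref{coro_specialization}, the torsion points at which the conclusion fails are not Zariski dense. By Laurent's theorem \cite{La}, their closure is a finite union of proper torsion cosets.
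\end{proof}

\begin{exem}\label{exem_limits}
\begin{enumerate}
\item The height is needed even when the local exponents are fixed. Lam\'e equations of index $1$ can have finite dihedral Galois groups of arbitrarily large order; see \cite{BW}. By Corollary \ref{coro_bound}, their heights tend to infinity with that order.
\item Theorem \ref{theo_rank_one} has no analogue on the Jacobian. On the curve $y^2=x(x-1)(x-s)$, a point with $x=2$ has infinite order for generic $s$. It is torsion for infinitely many $s\in\Qb$, and these parameters have bounded height by \cite{Sil}.
\item The results have no analogue for difference equations. For a root of unity $s$ of order $n$, the equation $y(z+1)=s\,y(z)$ has height $0$ and a cyclic Galois group of order $n$.
\end{enumerate}
\end{exem}

\subsection{Cases over a finitely generated field}
Let $K$ be a finitely generated field over $\Q$, with a big and nef polarization $\overline B$. Let $h^{\overline B}$ be the associated naive height on $\overline K$, as in \cite{Mo}. We identify $\Qb$ with a subfield of $\overline K$.

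\begin{theo}\label{theo_fg}
For all $r$, $d$ and $H$ there is an integer $N$, depending also on $K$ and $\overline B$, with the following property. If a system over $\overline K(z)$ has type $(r,d)$ and each of its coefficients $x$ satisfies $h^{\overline B}(x)\leq H$, then its Galois group has complexity at most $N$.
\end{theo}

We deduce this from the case of $\Qb$ by the following lemma.

\begin{lemm}\label{lemm_dense}
For all $n$ and $H$ there is a constant $H'$ with the following property. If the entries of $s\in\overline K^n$ have Moriwaki height at most $H$, then the Zariski closure of $s$ over $\Qb$ contains a dense set of $\Qb$-points of Weil height at most $H'$.
\end{lemm}

\begin{proof}
Let $e$ be the transcendence degree of $K$, which we may assume positive. Changing the big and nef polarization, or passing to a finite extension, changes the Moriwaki height by at most multiplicative and additive constants; see \cite[\S3.3]{Mo} and \cite[\S1.2]{LS}. So we may take $K=\Q(t_1,\dots,t_e)$ and $B=(\mathbb P^1_{\Z})^e$. As polarization $\overline L$ we take the product of the Fubini--Study bundles, with the metric scaled to make it ample.

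Let $x$ be an entry of $s$. Let $\Phi\in\Z[t_1,\dots,t_e,X]$ be an irreducible polynomial vanishing at $x$, of degree $D$ in $X$. Write $\mathrm m$ for the logarithmic Mahler measure. Gauss's lemma and the product formula give
\[
D\,h^{\overline B}(x)=\int_{B(\CC)}\mathrm m\big(\Phi(t,\cdot)\big)\,c_1(\overline L)^e+\sum_j\kappa_j\deg_{t_j}\Phi,
\]
where $\kappa_j>0$ is the arithmetic degree of the divisor $t_j=\infty$. The Fubini--Study average of $\log|t-\alpha|$ is $\frac12\log(1+|\alpha|^2)$, which is at least its average on the unit circle. Applying this in each variable, we see that the integral is at least $e!\,\mathrm m(\Phi)\geq0$. Let $\|\Phi\|_1$ be the sum of the absolute values of the coefficients of $\Phi$. Then
\[
\log\|\Phi\|_1\leq\mathrm m(\Phi)+\Big(D+\sum_j\deg_{t_j}\Phi\Big)\log2\leq DH_1,
\]
with $H_1$ depending only on $H$ and $\overline L$. If $\tau\in\Gm^e(\Qb)$ is a torsion point and $\Phi(\tau,X)$ has degree $D$, the heights of its roots have sum at most $\log\|\Phi\|_1$. Their average is therefore at most $H_1$.

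Choose a $\Q$-variety $W$ with function field $K(s)$, finite and \'etale over a dense open subset of $\Gm^e$. We may assume that $s$ is regular on $W$ and that the leading coefficients in $X$ of the polynomials $\Phi$ do not vanish on it. On the fiber above a torsion point, the average of $h(s(w))$ is at most $nH_1$. Thus the set of $w\in W(\Qb)$ with $h(s(w))\leq nH_1$ meets every such fiber. Its closure has dimension $e$ and is Galois stable, so it is all of $W$. The image of this set is dense in the closure of $s$ over $\Q$, hence in each geometric component of that closure. We take $H'=nH_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo_fg}]
Let $s$ be the tuple of the $(r^2+1)(d+1)$ coefficients of the system, and let $S$ be its Zariski closure over $\Qb$. By Lemma \ref{lemm_dense}, there is a sequence $s_i\in S(\Qb)$ of height at most $H'$ whose limit is a generic point of $S$. This defines an embedding of the algebraic closure of $\Qb(s)$ into $\bk$. Extension of the field of constants does not change the complexity of the Galois group $G$, so we may regard the system as defined over $\bk$.

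By Theorem \ref{theo_main} and Corollary \ref{coro_bound}, almost all $G_i$ have complexity at most $N=N(r,d,H')$. Each of them is cut out by a bounded number of polynomials of degree at most $N$. The limits of these polynomials cut out $G$ over $\Qs$. Hence $G$ has complexity at most $N$.
\end{proof}

\end{document}
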